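# Logarithmic eigenvalue rigidity for random biregular bipartite graphs of every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a uniformly random biregular bipartite graph whose two sides have comparable size $n$. We prove that, throughout the bulk, its eigenvalue counting function differs from an explicit deterministic function by $O(\log n)$. The degrees may be fixed, may grow at any rate, or may be proportional to $n$. In particular, the Marčenko–Pastur law holds on all bulk intervals of length $\gg(\log n)/n$ whenever the degrees diverge. We also improve bulk rigidity for random regular graphs of fixed degree on $N$ vertices from $N^{-1+o(1)}$ to $O((\log N)/N)$.

## 1. Results

Let $X$ be a uniformly random $m\times n$ zero–one matrix with row sums $k$ and column sums $d$. Assume
$$2\le d\le k,\qquad k\ge3,\qquad p:=k/n=d/m\le 1/2,$$
and put $\alpha=k/d=n/m$. Up to transposition and complementation, which preserve the nontrivial singular values, this excludes only unions of stars and unions of cycles.

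Let $\lambda_1\le\dots\le\lambda_m$ be the eigenvalues of $XX^T/(1-p)$. The adjacency eigenvalues of the bipartite graph are $\pm\sqrt{(1-p)\lambda_i}$, together with $n-m$ zeros. The biregular tree gives the probability measure [GM]
$$\nu(\mathrm d\lambda)=\frac{k\sqrt{(\lambda_+-\lambda)(\lambda-\lambda_-)}}{2\pi\lambda(dk-\lambda)}\,\mathrm d\lambda,\qquad \lambda_\pm=(\sqrt{k-1}\pm\sqrt{d-1})^2 .$$
Parametrize its support by $\lambda(\theta)=d+k-2+2\sqrt{(d-1)(k-1)}\cos\theta$, $0\le\theta\le\pi$. Let $\mathcal B_\vartheta=\{\lambda(\theta):\sin\theta\ge\vartheta\}$.

**Theorem 1.** There is an absolute constant $C$, and for each $A\ge1$ a constant $C_A$, such that for all parameters as above and all $\vartheta\in(0,1]$, with probability at least $1-n^{-A}$,
$$\sup_{\lambda\in\mathcal B_\vartheta}\big|\#\{i:\lambda_i>\lambda\}-m\,\nu(\lambda,\infty)\big|\le C_A(\alpha/\vartheta)^C\log n .$$

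Let $\mu_X=m^{-1}\sum_i\delta_{\lambda_i/k}$. Let $\mu_{\rm MP}$ be the Marčenko–Pastur law, with density $\frac{\alpha}{2\pi x}\sqrt{(x_+-x)(x-x_-)}$, where $x_\pm=(1\pm\alpha^{-1/2})^2$.

**Corollary 2.** Fix $A$, $\epsilon>0$ and an upper bound for $\alpha$. With probability at least $1-n^{-A}$ the following hold.

(a) If $\nu(-\infty,\gamma_i]=i/m$, then $|\lambda_i-\gamma_i|/k=O((\log n)/n)$ for all $\epsilon m\le i\le(1-\epsilon)m$.

(b) The Kolmogorov distance between $m^{-1}\sum_i\delta_{\lambda_i}$ and $\nu$ is $O(n^{-c})$, for an absolute $c>0$.

(c) If $d$ exceeds a constant, then for all intervals $I\subset[x_-+\epsilon,x_+-\epsilon]$,
$$|\mu_X(I)-\mu_{\rm MP}(I)|=O\Big(\frac{|I|}{d}+\frac{\log n}{n}\Big).$$

**Corollary 3.** Fix $k\ge3$, $A$ and $\epsilon>0$. For a uniformly random simple $k$-regular graph on $N$ vertices, with probability $1-O(N^{-A})$, every eigenvalue with index in $[\epsilon N,(1-\epsilon)N]$ is within $O((\log N)/N)$ of its Kesten–McKay quantile.

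### Previous results

Dumitriu and Johnson [DJ] proved the global Marčenko–Pastur law for diverging degrees $k=n^{o(1)}$. Their local law requires $\log k=o(\sqrt{\log n})$ and intervals of length at least of order $\max(1/k,(\log k)^2/\log n)$. Tran [T] obtained a short-interval law for faster-growing degrees.

The strongest result I know for this model is Yang's [Y]. It is a resolvent local law down to scale $\mathrm{polylog}(n)/n$, effective for $\log^4n\ll d\ll n^{2/3}$, up to logarithms. It locates normalized bulk eigenvalues to within $\mathrm{polylog}(n)\min(d,n^2/d^3)^{-1/4}$, which is never better than $n^{-1/8}$.

For fixed degrees, Huang and Xu [HX] prove a local law at scale $(\log n)^C/n$ for a different distribution, random lifts of a fixed graph of minimum degree at least three. For random regular graphs of fixed degree, local laws are due to [BHY, HY]. Huang, McKenzie and Yau [HMY] proved rigidity, with bulk error $N^{-1+o(1)}$. Bulk universality, which concerns microscopic limits, was proved in [HHW, O].

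### What is new

To my knowledge, Theorem 1 is the first local law for this model that covers all degrees. In Yang's range it improves bulk rigidity from at best $n^{-1/8}$ to $(\log n)/n$. It also identifies the correct reference law at this precision: the tree law, rescaled by $1-p$. Corollary 3 replaces the factor $N^{o(1)}$ of [HMY] by one logarithm in the bulk.

A logarithm is the true order of the maximal deviation for Wigner matrices [BLZ]. I do not prove a matching lower bound here. The bound near the spectral edges is not optimal, and eigenvectors are not treated, so the edge and eigenvector results cited above are not superseded.

### Method

We first replace the uniform measure, at polynomial cost, by the sequential sampler of Chen, Diaconis, Holmes and Liu [CDHL]. We then reveal rows one at a time and represent the unrevealed rows by a tree self-energy. The argument of a determinant, at a real energy, is nearly a martingale. When $t$ rows remain, its drift and variance per step are essentially $O(1/t)$. Summing over $t$ gives the logarithm.

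Tree self-energies as boundary conditions appear in [BHY]. Resolvent flows appear in [SW] and, for Erdős–Rényi graphs, in [HK]. Factoring a characteristic polynomial step by step goes back to [BHNY]. Section 2 is in the spirit of Hájek [Ha].

Throughout, $\|\cdot\|$ is the Euclidean or operator norm, and $\|\cdot\|_{\rm HS}$ is the Hilbert–Schmidt norm. Products of vectors are entrywise. We may assume that $n$ is large in terms of $A$, since otherwise Theorem 1 is trivial.

## 2. Conditioned Bernoulli vectors

Constants in this section are absolute. Let $q\in[0,1]^n$ satisfy $\sum q_i=k$. Put $v_i=q_i(1-q_i)$, $V=\sum v_i$ and $q_*=\max q_i$. Under $\mathbb P_q$, let the $x_i$ be independent Bernoulli$(q_i)$ variables, and put $y=x-q$. Then
$$y_i^2=v_i+(1-2q_i)y_i,\qquad x_iy_i=v_i+(1-q_i)y_i.\tag{1}$$

Write $f_I(s)=\mathbb P_q(\sum_{i\in I}x_i=s)$ and $\nabla f(s)=f(s-1)-f(s)$. For $i\in I$ and $I'\subset I$,
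$$f_I=f_{I\setminus i}+q_i\nabla f_{I\setminus i},\qquad \mathbb E_q\Big[\prod_{l\in I'}y_l\,;\sum_{l\in I}x_l=s\Big]=\Big(\prod_{l\in I'}v_l\Big)\nabla^{|I'|}f_{I\setminus I'}(s).\tag{2}$$
Fourier inversion and $|1-q_i+q_ie^{\mathrm i\phi}|\le e^{-v_i(1-\cos\phi)}$ give
$$\|\nabla^\ell f_I\|_\infty\le C\Big(1+\sum_{i\in I}v_i\Big)^{-(\ell+1)/2},\qquad 0\le\ell\le3.\tag{3}$$

Hoeffding [H1, Theorem 5] proved that, among sums of $n$ independent Bernoulli variables with integer mean $k$, the binomial minimizes the probability of the value $k$. With Stirling's formula this gives
$$\varpi(q):=f_{[n]}(k)\ \ge\ \varpi_0:=\varpi(p\mathbf 1)\ \ge\ ck^{-1/2}.\tag{4}$$

Let $\mathbb E$ denote expectation conditional on $\sum x_i=k$. For $v_j>0$, let $\mathbb E_j$ condition also on $x_j$. Let $(\mathbb E_\circ,I)$ stand for either $(\mathbb E,[n])$ or $(\mathbb E_j,[n]\setminus j)$.

Call a vector $\psi$ *balanced* if $\psi_i=a_iy_i+a_i'$, with deterministic $|a_i|\le1$ and $|a_i'|\le v_i/k$. For a matrix $H$, put $\widetilde H=(\sqrt{v_iv_l}\,H_{il})_{i,l}$.

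**Lemma 4.** Suppose $V\ge k/8$ and $q_*\le k/t$, where $t$ exceeds a large absolute constant.

(a) $\mathbb Ey_i^2=v_i(1+O(q_*/k))$. For $i\ne j$, $\mathbb E_jy_i^2=v_i(1-x_j/k+O(q_*/k))$.

(b) For complex $c_i$, $\mathbb E|\sum c_iy_i|^2\le(1+O(t^{-1/2}))\sum v_i|c_i|^2$.

(c) If $F$ is a polynomial of degree at most two in $(x_i)_{i\in I}$, then $\mathbb E_\circ|F|^2\le C\mathbb E_q|F|^2$. If $F=c_0+\sum c_iy_i$ with $|c_i|\le1$ and $\mathbb E_q|F|^2\le1$, then $\mathbb E|F|^2e^{|F|}\le C\mathbb E_q|F|^2$.

(d) For balanced $\psi,\psi'$ and deterministic $H$,
$$\Big|\mathbb E_\circ\sum_{i,l\in I,\ i\ne l}H_{il}\psi_i\psi_l'\Big|\le C\big(\|\widetilde H\|+t^{-1/2}\|\widetilde H\|_{\rm HS}\big).$$

*Proof.* Note that $q_*k^{-1/2}\le(q_*/k)^{1/2}\le t^{-1/2}$. Let $k'$ be the prescribed value of $\sum_Ix_i$. Provided $f_I(k')\ge ck^{-1/2}$, (2) and (3) give, for distinct $i,l\in I$,
$$\mathbb E_\circ y_i=v_i\big(\beta_1+O(q_*/k)\big),\qquad \mathbb E_\circ y_iy_l=v_iv_l\big(\beta_2+O(q_*k^{-3/2})\big).\tag{5}$$
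Here $\beta_\ell=\nabla^\ell f_I(k')/f_I(k')$, so $\beta_2=O(1/k)$.

For $I=[n]$ the proviso is (4), and $\sum y_i=0$ forces $\beta_1=O(q_*/k)$. Thus $\mathbb Ey_j=O(v_j/t)$. By Bayes' formula, $f_{[n]\setminus j}(k-x_j)=(1+O(1/t))\varpi(q)$ for both values of $x_j$. So (5) also holds for $\mathbb E_j$. In that case $\sum_Iy_i=-y_j$ and $\sum_Iv_i=k-O(kq_*)\ge k/9$, so $\beta_1=-x_j/k+O(q_*/k)$. Now (a) follows from (1).

For (b), the inequality $\sum_{l\ne i}\mathbb Ey_iy_l=-\mathbb Ey_i^2\le0$ lets us replace $\beta_2$ by $\min(\beta_2,0)$ in (5). Expand the square and discard the nonpositive term $\beta_2|\sum c_iv_i|^2$. By Cauchy–Schwarz the errors are $O(q_*k^{-1/2})\sum v_i|c_i|^2$.

For (d), (5) expresses $\mathbb E_\circ\psi_i\psi'_l$ as four products of the form $z_iz_l'$, with $|z_i|,|z_i'|\le Cv_i/\sqrt k$, plus $O(q_*k^{-3/2}v_iv_l)$. Deleting the diagonal of $\widetilde H$ at most doubles its norm, so each product contributes $O(\|\widetilde H\|)$. The error contributes $O(q_*k^{-1/2}\|\widetilde H\|_{\rm HS})$.

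For (c), since $v_i\le V/16$, we can split $I$ into at most 17 blocks, each of total variance at most $V/8$. By (3), the conditional law of the variables in any two blocks has bounded density with respect to $\mathbb P_q$. Expand $F$ in the $\mathbb P_q$-orthogonal monomials $1,y_i,y_iy_l$ and group them by blocks. The triangle inequality gives the first claim.

For the second claim, split $F$ into $c_0$ and the real and imaginary parts $F'$ of its block sums. There are at most 35 terms, so
$$|F|^2e^{|F|}\le C|c_0|^2+C\sum_{F'}(\cosh(36F')-1).$$
Apply the density bound and $\mathbb E_q\cosh(36F')\le\exp(C\sum v_i|c_i|^2)$. ∎

## 3. Replacing the uniform measure

Let $x^{(1)},\dots,x^{(m)}$ be the rows of $X$, viewed as column vectors. We reveal them in decreasing order. Put
$$q^{(t)}=\frac1t\sum_{s\le t}x^{(s)},\qquad y^{(t)}=x^{(t)}-q^{(t)},\qquad V_t=\sum_iq_i^{(t)}(1-q_i^{(t)}).$$
The vector $q^{(t)}=(d\mathbf 1-\sum_{s>t}x^{(s)})/t$ is known before row $t$ is revealed. Its entries are at most $d/t$.

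Let $\mathbb P$ be the uniform law of $X$. Define a second law $\mathbb Q$ by drawing $x^{(t)}$, for $t=m,\dots,1$, from $\mathbb P_{q^{(t)}}$ conditioned on having sum $k$. Without the conditioning, this would produce independent uniform $d$-subsets as columns. Hence
$$\mathbb Q(X)=\binom md^{-n}\prod_t\varpi(q^{(t)})^{-1}$$
for every $X$ with the prescribed margins. Summing over $X$ and using (4) shows that there are at least $\binom md^n\varpi_0^m$ such matrices. Therefore
$$\mathbb P(X)\le\mathbb Q(X)\prod_{t=1}^m\frac{\varpi(q^{(t)})}{\varpi_0}.\tag{6}$$

**Lemma 5.** There is a set $\mathcal E$ with $\mathbb P(\mathcal E^c)\le n^{-A-1}$ on which $\mathbb P(X)\le n^{C_A}\mathbb Q(X)$, and $V_t\ge k/8$ for all $t\ge C_A$.

*Proof.* **The variances.** The number of ways to complete two given rows depends only on their overlap, and is nonincreasing in it. Indeed, lowering the overlap by one changes two residual column sums from $(d-2,d)$ to $(d-1,d-1)$. With all other columns fixed, the number of fillings of these two changes from $\binom{2\ell}{\ell-1}$ to $\binom{2\ell}{\ell}$. Here $2\ell$ is the number of rows that still need exactly one entry.

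So the overlap is stochastically dominated by that of two independent uniform $k$-subsets. The Chernoff bound holds for sampling without replacement [H2]. It shows that the overlap exceeds $3k/4$ with probability at most $p^{ck}$, since $p\le1/2$. This is at most $n^{-A-4}$ if $k\ge k_0(A)$.

If no overlap exceeds $3k/4$, then for $t\ge2$,
$$V_t=t^{-2}\sum_{s,s'\le t}\big(k-\langle x^{(s)},x^{(s')}\rangle\big)\ge k/8.$$
If instead $k<k_0$, then $V_t\ge k(1-d/t)\ge k/2$ for $t\ge2k_0$, deterministically. In both cases, outside probability $n^{-A-2}$, the claim about $V_t$ holds and $1+V_t\ge k/C_A$ for all $t\ge2$.

**The factors in (6).** Put $\phi_t=\|q^{(t)}-p\mathbf 1\|^2/k$. Fix $t\ge2$ and write $q=q^{(t)}$. Along the segment from $p\mathbf 1$ to $q$, the total variance is at least $V_t$. The derivative of $\varpi$ along this segment is
$$\sum_i(q_i-p)\nabla f_{[n]\setminus i}(k)=\frac1{2n}\sum_{i,l}(q_i-q_l)\big(\nabla f_{[n]\setminus i}(k)-\nabla f_{[n]\setminus l}(k)\big),$$
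with $f$ evaluated at the current point. By (2) and (3), the last bracket has modulus at most $C_A|q_i-q_l|k^{-3/2}$. Hence $\varpi(q)/\varpi_0\le1+C_A\phi_t$. The factor $t=1$ is at most $C\sqrt k$.

**Summation.** Under $\mathbb P$, exchangeability of the unrevealed rows makes $y^{(t)}$ conditionally centered. Also $q^{(t-1)}=q^{(t)}-y^{(t)}/(t-1)$ and $\|y^{(t)}\|^2\le2k$. Thus
$$(t-1)(\phi_{t-1}-\phi_t)\le\chi_t+\frac2{t-1},\qquad \chi_t:=-\frac2k\langle q^{(t)}-p\mathbf 1,y^{(t)}\rangle .$$
Since $\phi_m=0$, summing gives $\sum\phi_t\le\sum\chi_t+2\log(em)$.

The variable $\chi_t$ is conditionally centered and $\chi_t^2\le8\phi_t$. So $e^{\chi_t/8-\phi_t/16}$ has conditional mean at most one. It follows that $\exp(\sum\phi_t/16)$ has mean at most $(em)^{1/4}$. Therefore $\sum\phi_t\le C_A\log n$ outside probability $n^{-A-2}$. Insert these bounds in (6). ∎

## 4. A resolvent flow at a real energy

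Fix $\lambda=\lambda(\theta)$ with $0<\theta<\pi$, and put $K=2\alpha/\sin\theta$. **Until the end of the proof of Theorem 1, the constants in $O(\cdot)$, $\lesssim$ and $\asymp$ are at most $K^C$, with $C$ absolute.**

### 4.1 Tree quantities

Define
$$\sigma=-1-\sqrt{\tfrac{k-1}{d-1}}\,e^{-\mathrm i\theta},\quad g=\frac{-1}{\lambda+d\sigma},\quad h=\frac{-1}{\lambda+(d-1)\sigma},\quad b=\frac hg,\quad\omega=\frac1{1+kh}.$$
Direct calculation gives $\sigma h=e^{-\mathrm i\theta}/\sqrt{(d-1)(k-1)}$ and $\sigma(1+(k-1)h)=-1$. Consequently
$$b=\frac1{1+\sigma g}=1-\sigma h,\quad \omega b=-\sigma,\quad \frac{\operatorname{Im}g}{\operatorname{Im}\sigma}=d|g|^2,\quad |\sigma b|^2(d-1)|g|^2=\frac1{k-1}.\tag{7}$$
The numbers $\operatorname{Im}\sigma,|\sigma|,|b|,|\omega|$ are $\asymp1$. The numbers $|g|,|h|,\operatorname{Im}g,\operatorname{Im}h$ are $\asymp1/k$. Since $|g|^{-2}=\lambda(dk-\lambda)/(d-1)$, the density of $m\nu$ is $n\operatorname{Im}g/\pi$.

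Put $\varphi=k\arg(1+\sigma g)+\arg(1+kh)$, using principal arguments. Then $\varphi=O(1)$, and
$$n\arg g-m\varphi=\pi\big(n-m\nu(\lambda,\infty)\big).\tag{8}$$
To check this, use $h-\omega h^2=g$ to compute
$$\partial_\lambda\Big[\log g-d\log\frac gh-\frac dk\log(1+kh)\Big]=-(d-1)g(1+d\,\partial_\lambda\sigma)+dg(1+(d-1)\partial_\lambda\sigma)=g.$$
So the two sides of (8) have the same derivative. As $\theta\downarrow0$, $g$ has a negative limit and $b,\omega$ have positive limits, so both sides tend to $\pi n$.

### 4.2 The process

For $t\ge2$, put
$$c_t=\frac{t}{(t-1)(1-p)},\qquad w^{(t)}=\sqrt{c_t}\,y^{(t)},\qquad\rho^{(t)}=\frac{t\,q^{(t)}(\mathbf 1-q^{(t)})}{1-p}.$$
The usual updating formula for a sample covariance matrix gives
$$\sum_{t=2}^mw^{(t)}(w^{(t)})^T=\frac{X^TX-mp^2\mathbf 1\mathbf 1^T}{1-p},\qquad\rho^{(t-1)}=\rho^{(t)}-(w^{(t)})^2.\tag{9}$$
We have $\rho^{(m)}=d\mathbf 1$, and every nonzero entry of $\rho^{(t)}$ lies in $[1-1/t,d]$.

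Start from $M_m=g^{-1}I$. Consider the step revealing row $t$. We drop the index $t$, and use a prime for values after the step. Put
$$G=M^{-1},\qquad W=\operatorname{diag}(w),\qquad Y=WGW,\qquad Y_0=g\operatorname{diag}(x).$$
Write $Z_o$ for the off-diagonal part of a matrix $Z$. Let $U=[\,I\ \ \mathbf 1\,]$, an $n\times(n+1)$ matrix. For symmetric $Z$, define
$$\|Z\|_U^2=\|U^TZU\|_{\rm HS}^2=\|Z\|_{\rm HS}^2+2\|Z\mathbf 1\|^2+|\mathbf 1^TZ\mathbf 1|^2 .$$
We measure $Y-Y_0$ by
$$N=Y_o,\qquad\varepsilon_j=Y_{jj}-gx_j,\qquad\Sigma=\sum_j\varepsilon_j,$$
$$\xi=\|N\|_U+\|\varepsilon\|+|\Sigma|,\qquad\eta=\frac1k\sum_{j:\,x_j=0}|\varepsilon_j| .$$
Let $\xi_j,\eta_j$ be $\xi,\eta$ with $\varepsilon_j$ replaced by zero. Then $\|Y-Y_0\|_U\le2\xi$, $\xi_j\le2\xi$ and $\xi\le\xi_j+2|\varepsilon_j|$.

Fix a threshold $\xi_*=K^{-C}$, to be chosen in Section 5.

- If $\xi\le\xi_*$, *accept* the row and set $M'=M+ww^T+\sigma W^2$.
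- Otherwise *reject* it and set $M'=M$.

This is only bookkeeping, and does not affect the law of $X$. Let $S$ be the sum of $ww^T$ over the rows accepted so far. Let $\kappa$ be the sum of $w^2$ over those rejected. By (9),
$$M=S-\lambda-\sigma P,\qquad P=\operatorname{diag}(\rho+\kappa).\tag{10}$$

Lemma 6 shows inductively that $M$ is invertible. From (10) we get the Ward identity $\operatorname{Im}G=(\operatorname{Im}\sigma)G^*PG$. Hence, for real vectors $a$,
$$\sum_i(\rho_i+\kappa_i)|(Ga)_i|^2=\frac{\operatorname{Im}a^TGa}{\operatorname{Im}\sigma},\qquad\|P^{1/2}GP^{1/2}\|\le\frac1{\operatorname{Im}\sigma}.\tag{11}$$
In particular $\operatorname{Im}G_{jj}\ge0$ and $|Y_{jj}|\le\rho_j|G_{jj}|\lesssim1$.

For an invertible matrix with nonpositive imaginary part, let $\arg\det$ be the sum of the arguments of its eigenvalues, each taken in $[-\pi,0]$. This is continuous on such matrices.

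### 4.3 An accepted step

Put $b_i=1-\sigma hx_i$. Then $\mathbf b=(b_i)=U\hat{\mathbf b}$, where $\hat{\mathbf b}=(-\sigma hx,1)$ has norm $O(1)$. Define
$$L_j=\sum_{i,l\ne j}b_ib_l(Y-Y_0)_{il}=b^2(\Sigma-\varepsilon_j)+\sum_{i,l\ne j}b_ib_lN_{il}+O(\eta_j).\tag{12}$$
The bound on $\hat{\mathbf b}$ gives $|\mathbf b^TZ\mathbf b|\lesssim\|Z\|_U$ and $|L_j|\lesssim\xi_j$.

**Lemma 6.** Let $\xi_*\le K^{-C}$ with $C$ large. At an accepted step $M'$ is invertible, and $G'=G-GW\Gamma WG$, where $\Gamma=U\hat\Gamma U^T$ and $\|\hat\Gamma\|\lesssim1$. Moreover, with constants independent of $\xi_*$:

(a) For symmetric $Z$ with zero diagonal, $\operatorname{tr}\Gamma Z=\omega\,\mathbf b^TZ\mathbf b+O(\xi\|Z\|_U)$.

(b) $\Gamma_{jj}=-\omega^2b_j^2L_j+O\big(\xi\xi_j+(1-x_j)/k\big)$.

(c) The number $\arg\det M'-\arg\det M-\varphi$ is $O(\xi)$, and equals $\operatorname{Im}(\omega\,\mathbf b^TN\mathbf b)+O(\eta+\xi^2)$.

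*Proof.* We have $M'=M+WU\mathsf BU^TW$, with $\mathsf B=\operatorname{diag}(\sigma,\dots,\sigma,1)$. Woodbury's formula applies with $\hat\Gamma=(\mathsf B^{-1}+U^TYU)^{-1}$, once this inverse exists. At $Y=Y_0$, block inversion gives
$$\hat\Gamma_0=\sigma\operatorname{diag}(\mathbf b,0)+\omega\hat{\mathbf b}\hat{\mathbf b}^T,\qquad\Gamma_0=\sigma\operatorname{diag}(\mathbf b)+\omega\mathbf b\mathbf b^T.$$
Thus $\|\hat\Gamma_0\|\lesssim1$. By the Neumann series, $\hat\Gamma$ exists and $\|\hat\Gamma-\hat\Gamma_0\|_{\rm HS}\lesssim\xi$. This proves (a).

The key cancellation, which follows from (7), is
$$(\Gamma_0)_{jj}=-\sigma^2g(1-x_j).\tag{13}$$
Define $\Gamma^-$ like $\Gamma$, but with $\varepsilon_j$ replaced by zero. We have $\Gamma_0e_j=\omega b_j(\mathbf b-b_je_j)+(\Gamma_0)_{jj}e_j$. So the Neumann series gives
$$\Gamma^-_{jj}=-\omega^2b_j^2L_j+O\big(\xi_j^2+(1-x_j)/k\big).$$
The resolvent identity gives $\Gamma_{jj}=\Gamma_{jj}^-(1-\varepsilon_j\Gamma_{jj})$. This proves (b).

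For (c), move from $M$ to $M'$ by first adding $s\sigma W^2$ and then $sww^T$, with $0\le s\le1$. The imaginary part stays nonpositive. Along this path the determinant, divided by $\det M$, is $\det(I+\mathsf B_sU^TYU)$ for the corresponding diagonal matrix $\mathsf B_s$.

At $Y=Y_0$ this expression is $(1+s\sigma g)^k$ on the first leg and $(1+\sigma g)^k(1+skh)$ on the second. Its argument therefore changes by $\varphi$. Moreover $|1+s\sigma g|\ge|g|(d-1)\operatorname{Im}\sigma\gtrsim1$ and $|1+skh|\gtrsim1$. Block inversion then bounds $(I+\mathsf B_sU^TY_0U)^{-1}$ by $O(1)$. So the determinant stays nonzero while $Y_0$ is deformed linearly to $Y$.

By homotopy, the number in (c) is
$$\operatorname{Im}\operatorname{tr}\log\big(I+\hat\Gamma_0U^T(Y-Y_0)U\big)=\operatorname{Im}\operatorname{tr}\Gamma_0(Y-Y_0)+O(\xi^2).$$
By (13), the last trace is $\omega\mathbf b^TN\mathbf b-\sigma^2g\sum_{x_j=0}\varepsilon_j$. The second term is $O(\eta)$. It is also $O(\xi)$, because $|\sum_{x_j=0}\varepsilon_j|\le|\Sigma|+\sqrt k\|\varepsilon\|$. ∎

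## 5. The one-step estimate

Put $\delta_i=G_{ii}-g$. We follow the number $J$ of rejected rows, and
$$T=\sum_i\rho_iG_{ii}-gkt,\qquad D=\sum_i\rho_i|\delta_i|^2,\qquad R=\sum_i\kappa_iG_{ii},$$
$$\Phi=\arg\det M+n\arg g-(m-t-J)\varphi .$$
All five vanish at $t=m$. Write $\Delta$ for the increment in one step, and put $\Psi=\sum_iw_i^2|\delta_i|^2$. Let $\mathbb E$ be expectation under $\mathbb Q$, given the previously revealed rows.

**Proposition 7.** One can choose $\xi_*=K^{-C}$ so that the following holds. Suppose $V_t\ge k/8$ and $|T|,|R|,D\le\Lambda\le t$, where $\Lambda$ exceeds a large absolute constant. Put
$$r=1/t+(\Lambda/t)^{3/2},\qquad u=r+D/t .$$
Then:

(i) $\mathbb E\Delta J+|\mathbb E\Delta\Phi|+|\mathbb E\Delta R|\lesssim u$, and $|\mathbb ET'|\le|T|+O(u)$.

(ii) $\mathbb E\Delta D\le-u/5+O(r)$.

(iii) All five increments are $O(\Xi+|\Sigma|+\Psi)$, for a random variable $0\le\Xi\le1$ with $\mathbb E\Xi^2\lesssim u$.

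*Proof.* Lemma 4 applies, because $q_*\le d/t\le k/t$. We repeatedly use
$$\frac{q_*^2}k\le\frac{q_*}k\le\frac1t\le r\le u\le\frac{3\Lambda}t,\qquad\frac{|T|^2}{t^2}\le r,\qquad\sum_i(\rho_i+\kappa_i)\operatorname{Im}G_{ii}\lesssim t .$$
If $\rho_i=0$, then $y_i=w_i=0$, and we omit terms containing these factors. If $\rho_i>0$, then $|\delta_i|\lesssim\rho_i|\delta_i|\lesssim1$.

**Step 1: moments.** For deterministic symmetric $H$, Lemma 4(c) gives
$$\mathbb E\|(WHW)_o\|_U^2\lesssim\|\widetilde H\|_{\rm HS}^2.\tag{14}$$
Suppose $H=G$, or $H=G\operatorname{diag}(a)G$ with $|a_i|\lesssim\rho_i+\kappa_i$. Since $v_i\le\rho_i/t$, (11) gives
$$\|\widetilde H\|\lesssim1/t,\qquad\|\widetilde H\|_{\rm HS}^2\lesssim t^{-2}\sum_i\rho_i\operatorname{Im}G_{ii}\lesssim1/t.\tag{15}$$
Thus $\mathbb E\|N\|_U^2\lesssim1/t$. The same holds under $\mathbb E_j$, since row and column $j$ contribute $O(w_j^2\sum_iv_i|G_{ij}|^2)=O(1/t)$.

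By (1), $(b_iw_i)_i$ is an $O(1)$ multiple of a balanced vector. Lemma 4(d) therefore gives
$$\mathbb E\,\mathbf b^TN\mathbf b=O(1/t),\qquad\mathbb E_j\sum_{i,l\ne j}b_ib_lN_{il}=O(1/t).\tag{16}$$

For the diagonal, write $\varepsilon_i=w_i^2\delta_i+g(w_i^2-x_i)$. Since $p,1/t\le q_*$, we have $|w_i^2-x_i|\lesssim q_*x_i+q_i^2$. Hence $\|\varepsilon\|\le\sqrt{c_t\Psi}+O(t^{-1/2})$. By (1) and $\sum y_i=0$,
$$\Sigma=\frac{T+gk}{t-1}+c_t\sum_i\big((1-2q_i)\delta_i-2gq_i\big)y_i.\tag{17}$$
Lemma 4(a),(b) now give
$$\mathbb E\Psi=\frac Dt+O(r),\qquad\max\big(\mathbb E|\Sigma|^2,\mathbb E\|\varepsilon\|^2\big)\le\frac D{(1-p)t}+O(\sqrt{ur}).\tag{18}$$

The quantity $\Sigma-\varepsilon_j$ differs from (17) with its $j$th summand omitted by $-\rho_j\delta_j/(t-1)+O(|g|q_*)=O(1/t)$. Also $\sum_{x_i=0}w_i^2\lesssim kq_*$, so Cauchy–Schwarz gives $\eta\lesssim1/t+\sqrt{\Psi/t}$. The bounds on $\|\varepsilon\|$ and $\eta$ remain true with index $j$ omitted on both sides. By Lemma 4(a),(c),
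$$\mathbb E\xi^2,\ \mathbb E_j\xi_j^2\lesssim u,\qquad\mathbb E\eta^2,\ \mathbb E_j\eta_j^2\lesssim u/t.\tag{19}$$

Finally, Lemma 4(a) gives $\mathbb E_jw_i^2=\frac{\rho_i}{t-1}(1-x_j/k+O(q_*/k))$ for $i\ne j$. The same formula without $x_j/k$ holds under $\mathbb E$. When these are summed against $G_{ii}$, the error is
$$\lesssim\frac{q_*}k\sum_iv_i|G_{ii}|\lesssim\frac{q_*}k(1+\sqrt{ku})\lesssim u.$$
Using $\sum_{i\ne j}x_i=k-x_j$, (12), (16) and (19), we obtain
$$\mathbb E\Sigma=\frac Tt+O(u),\qquad\mathbb E_jL_j=b^2\Big(1-\frac{x_j}k\Big)\frac Tt+O(u).\tag{20}$$

**Step 2: the quadratic part of $\Delta D$.** We prove
$$\mathbb E\sum_i\rho_i'|\Delta G_{ii}|^2\le\frac{3D}{4t}+O(\sqrt{ur}).\tag{21}$$
Only accepted steps contribute. Let $F_i=WGe_i$, with entries $F_{ij}=w_jG_{ij}$. Put $\Omega_i=\|(F_iF_i^T)_o\|_U$. By (14) and (11),
$$\mathbb E\sum_i\rho_i\Omega_i^2\lesssim t^{-2}\sum_i\rho_i(\operatorname{Im}G_{ii})^2\lesssim1/t.\tag{22}$$
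Lemma 6(a) gives $\Delta G_{ii}=-\sum_j\Gamma_{jj}F_{ij}^2+O(\Omega_i)$. Expand the square of this sum, and use that nonzero $\rho_i'$ are at least $1-1/(t-1)$. We get
$$\sum_i\rho_i'\Big|\sum_j\Gamma_{jj}F_{ij}^2\Big|^2\le(1+O(1/t))\sum_j|\Gamma_{jj}|^2s_j^2+O\Big(\sum_i\rho_i\Omega_i^2\Big),\tag{23}$$
where $s_j=\sum_i\rho_i'|F_{ij}|^2$. By (11), (7) and $\rho_j'=\rho_j-w_j^2$,
$$s_j\le\frac{\operatorname{Im}Y_{jj}}{\operatorname{Im}\sigma}-|Y_{jj}|^2\le(d-1)|g|^2x_j+O(|\varepsilon_j|).$$

Lemma 6(b) gives $|\Gamma_{jj}|\lesssim\xi+(1-x_j)/k$. When $x_j=1$ it also gives, with (12),
$$\Gamma_{jj}=-\sigma^2b^2(\Sigma-\varepsilon_j)+O(\|N\|_U+\eta+\xi^2).$$
The last identity in (7) therefore yields
$$\sum_j|\Gamma_{jj}|^2s_j^2\le\frac1{(k-1)^2}\sum_{j:\,x_j=1}|\Sigma-\varepsilon_j|^2+O\big(\xi^3+\xi\|N\|_U+\xi\eta+\eta^2\big).$$
Expanding the squares,
$$\sum_{j:\,x_j=1}|\Sigma-\varepsilon_j|^2\le(k-2)|\Sigma|^2+\|\varepsilon\|^2+2k\eta|\Sigma|.$$
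By (18) and (19), it follows that
$$\mathbb E\,1_{\rm acc}\sum_j|\Gamma_{jj}|^2s_j^2\le\frac D{(k-1)(1-p)t}+O(\xi_*u+\sqrt{ur}).$$

We have $(k-1)(1-p)\ge3/2$, both for $k\ge4$ and for $k=3$, $n\ge12$. No constant so far depends on $\xi_*$. Fix $\xi_*=K^{-C}$ so that the term $O(\xi_*u)$ is at most $u/12$. Then (22), (23) and Cauchy–Schwarz prove (21).

From now on constants may depend on $\xi_*$. In particular $\xi\gtrsim1$ on rejection.

**Step 3: linear statistics of the increments.** Consider
$$\Theta=\sum_i(a_i\rho_i'+a_0\kappa_i)\Delta G_{ii},$$
where $(a,a_0)$ is one of $(\mathbf 1,0)$, $(\bar\delta\,1_{\rho>0},0)$ and $(0,1)$. In each case $|a_i|\lesssim1$. Put $H=G\operatorname{diag}(a\rho+a_0\kappa)G$. Then
$$\Theta=-1_{\rm acc}\operatorname{tr}\Gamma Z,\qquad Z=WHW-Y\operatorname{diag}(a)Y.$$

*Off-diagonal part.* Put
$$Z_1=(WHW)_o-g\operatorname{diag}(ax)N-gN\operatorname{diag}(ax).$$
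Then $Z_1-Z_o=\operatorname{diag}(a\varepsilon)N+N\operatorname{diag}(a\varepsilon)+(N\operatorname{diag}(a)N)_o$. For any vector $z$ we have $\|U^T\operatorname{diag}(z)\|\le\sqrt2\|z\|$. Together with (14) and (15), this gives
$$\|Z_o-Z_1\|_U\lesssim\xi\|N\|_U,\qquad\mathbb E\|Z_1\|_U^2\lesssim1/t.$$
By Lemma 6(a),
$$1_{\rm acc}\operatorname{tr}\Gamma Z_o=\omega\,\mathbf b^TZ_1\mathbf b+O\big(\xi(\|Z_1\|_U+\|N\|_U)\big).$$
This also holds on rejection, because $\xi\gtrsim1$ there. By (1), both $(b_iw_i)_i$ and $(ga_ix_ib_iw_i)_i$ are $O(1)$ multiples of balanced vectors. So Lemma 4(d) and (15) give $\mathbb E\,\mathbf b^TZ_1\mathbf b=O(1/t)$. The off-diagonal part thus contributes $O(\sqrt{ur})$ to $\mathbb E\Theta$.

*Diagonal part.* We have $Z_{jj}=z_j-\sum_ia_iN_{ij}^2$, where
$$z_j=w_j^2H_{jj}-a_jY_{jj}^2=w_j^2\sum_i\big(a_i(\rho_i-1_{i=j}w_j^2)+a_0\kappa_i\big)G_{ij}^2.\tag{24}$$
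The terms $N_{ij}^2$ contribute $O(1/t)$ to $\mathbb E\Theta$. Crucially, $z_j$ depends on the new row only through $x_j$.

Put $\zeta^2=t^{-1}\sum_i(|a_i|^2\rho_i+a_0\kappa_i)\operatorname{Im}G_{ii}$. By (11) and Cauchy–Schwarz,
$$|z_j|\lesssim\operatorname{Im}Y_{jj},\qquad|z_j|^2\lesssim\operatorname{Im}Y_{jj}\cdot w_j^2\sum_i(|a_i|^2\rho_i+a_0\kappa_i)|G_{ij}|^2.$$
The last factor, summed over $j$, has mean $O(\zeta^2)$. Also $\operatorname{Im}Y_{jj}\lesssim1$ and $\mathbb E\operatorname{Im}\operatorname{tr}Y\lesssim1$. Hence
$$\mathbb E\sum_j|z_j|\lesssim\zeta,\qquad\mathbb E\sum_j|z_j|^2\lesssim\zeta^2,\qquad\frac1k\sum_j|z_j|(1-x_j)\lesssim\eta.\tag{25}$$

Lemma 6(b), with $1_{\rm acc}\Gamma_{jj}$ on the left, also holds on rejection, since there $|L_j|\lesssim\xi_j\lesssim\xi\xi_j$. Put $\gamma=\sigma^2b^2(k-1)/k$. Using (19), (20) and $\xi\le\xi_j+2|\varepsilon_j|$,
$$\mathbb E_j[1_{\rm acc}\Gamma_{jj}]=-\gamma\frac Tt+O\Big(u+|\varepsilon_j|\sqrt u+\frac{1-x_j}k\Big).$$
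When $x_j=0$, the coefficient of $T/t$ differs from $-\gamma$ by $O(1/k)$, which the last error term absorbs.

Multiply by $z_j$, sum over $j$, and apply (25) and Cauchy–Schwarz. Adding the off-diagonal part gives
$$\mathbb E\Theta=\gamma\frac Tt\,\mathbb E\sum_jz_j+O(\zeta u+\sqrt{ur}).\tag{26}$$
For the first choice of $(a,a_0)$, $\zeta\lesssim1$. For the other two, $\zeta^2\lesssim\Lambda/t$, so (25) and (26) give
$$\mathbb E\Theta=O(\sqrt{ur}).\tag{27}$$

**Step 4: the drifts.** By (19), $\mathbb E\Delta J\lesssim u$. By Lemma 6(c), $\Delta\Phi=\operatorname{Im}(\omega\mathbf b^TN\mathbf b)+O(\eta+\xi^2)$. This also holds on rejection, when $\Delta\Phi=0$. So (16) and (19) give $\mathbb E\Delta\Phi=O(u)$.

With the third choice of weights, $\Delta R=\Theta+1_{\rm rej}(gk+\Sigma)=\Theta+O(\xi^2)$. By (27), its mean is $O(u)$.

With the first choice, $\Delta T=\Theta-\Sigma$. By (24), (11) and (7),
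$$\sum_j|z_j|\le\sum_j\Big(\frac{\operatorname{Im}Y_{jj}}{\operatorname{Im}\sigma}-|Y_{jj}|^2\Big)\le k(d-1)|g|^2+O(\xi)=|\gamma|^{-1}+O(\xi).$$
Thus (20) and (26) give
$$|\mathbb ET'|\le\Big(1-\frac1t\Big)|T|+\big(1+O(\sqrt u)\big)\frac{|T|}t+O(u)\le|T|+O(u).$$
This proves (i).

With the second choice, $\Delta D=-\Psi+2\operatorname{Re}\Theta+\sum_i\rho_i'|\Delta G_{ii}|^2$. By (18), (21) and (27),
$$\mathbb E\Delta D\le-\frac D{4t}+O(\sqrt{ur})\le-\frac u5+O(r).$$
This proves (ii).

**Step 5: sizes of the increments.** At an accepted step, (11) gives
$$\sum_i(\rho_i+\kappa_i)|\Delta G_{ii}|\lesssim\sum_i(\rho_i+\kappa_i)\|U^TF_i\|^2\lesssim|\operatorname{tr}U^TYU|=|2gk+2\Sigma+\mathbf 1^TN\mathbf 1|\lesssim1.$$
So each $\Theta$, and also $\sum_i\rho_i'|\Delta G_{ii}|^2$, is $O(1)$. By (21), the latter has second moment $O(u)$.

On acceptance $\sum|z_j|\lesssim\operatorname{Im}\operatorname{tr}Y\lesssim1$, so Step 3 gives $|\Theta|\lesssim\xi+\eta+\|Z_1\|_U$. Hence $\mathbb E|\Theta|^2\lesssim u$. Finally, $|\Delta\Phi|+\Delta J\lesssim\min(1,\xi)$. The increment formulas in Step 4 now give (iii). ∎

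## 6. Proofs of the main results

### Proof of Theorem 1

**A supermartingale.** Write $\langle z\rangle=\sqrt{1+|z|^2}$ for $z\in\mathbb C$. This function is 1-Lipschitz and has Hessian at most the identity. So a complex random variable $z$ satisfies
$$\mathbb E\langle z\rangle\le\langle\mathbb Ez\rangle+\tfrac12\mathbb E|z-\mathbb Ez|^2.\tag{28}$$

Under the hypotheses of Proposition 7, $\Sigma$ and $\Psi$ are affine in $y$, with coefficients $O(1)$ and $\mathbb P_q$-second moments $O(u)$. By (iii) and Lemma 4(c), all five increments have second moment $O(u)$. Define
$$\mathcal L=\langle T\rangle+\langle R\rangle+\langle\Phi\rangle+J+\beta D.$$
By (i), (ii) and (28), we can choose $1\le\beta\le K^C$ so that $\mathbb E\Delta\mathcal L\le-u+O(r)$.

For $s\le K^{-C}$, (iii) and Lemma 4(c) also give $\mathbb E(\Delta\mathcal L)^2e^{s|\Delta\mathcal L|}\lesssim u$. By Taylor's formula there are $B\ge1$ and $s>0$, with $B,1/s\le K^C$, such that
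$$\mathbb Ee^{s\Delta\mathcal L}\le1-su+sBr+O(s^2u)\le e^{sBr}.$$

Take $\Lambda=C_A'(B/s)\log n$, with $C_A'$ large, and $t_0=\lceil64B^2\Lambda\rceil$. If $t_0\ge m$, the estimate (31) below is trivial. Otherwise run the process from $t=m$. Stop it as soon as $\mathcal L>\Lambda$, or $V_t<k/8$, or $t=t_0$. Proposition 7 applies at every step before stopping. Initially $\mathcal L=3$, and
$$3+B\sum_{t_0<t\le m}\Big(\frac1t+\Big(\frac\Lambda t\Big)^{3/2}\Big)\le3+B\log m+2B\Lambda\sqrt{\Lambda/t_0}\le\Lambda/2.$$
By optional stopping, the $\mathbb Q$-probability of stopping with $\mathcal L>\Lambda$ is at most $e^{-s\Lambda/2}$.

By Lemma 5, for $C_A'$ large, the following holds on $\mathcal E$ outside a set of $\mathbb P$-probability $n^{-A-3}$: the process reaches $t_0$ with $\mathcal L\le\Lambda$. At that time, by (8),
$$\arg\det M=-\pi\big(n-m\nu(\lambda,\infty)\big)+O(\Lambda),\qquad\operatorname{tr}PG=T+gkt_0+R=O(\Lambda).\tag{29}$$

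**Removing the self-energy.** As $X$ and the set of accepted rows vary, only finitely many matrices $S$ can occur. Assume that $\lambda$ is not an eigenvalue of any of them.

The matrices $M+\tau\sigma P$, $0\le\tau\le1$, join $M$ to $S-\lambda$ and have nonpositive imaginary part. They are invertible: for $\tau<1$, taking imaginary parts shows that a null vector is annihilated by $P$, and hence by $M$.

Let $\mu_1,\dots,\mu_n$ be the eigenvalues of $\sigma P^{1/2}GP^{1/2}$. Along this path, $\arg\det$ changes by $\sum_i\arg(1+\mu_i)$. For every $\mu\ne-1$ we have $|\arg(1+\mu)-\operatorname{Im}\mu|\le C|\mu|^2$. By Schur's inequality $\sum|\mu_i|^2\le\|\sigma P^{1/2}GP^{1/2}\|_{\rm HS}^2$ and (11),
$$|\arg\det(S-\lambda)-\arg\det M|\lesssim|\operatorname{tr}PG|+\|P^{1/2}GP^{1/2}\|_{\rm HS}^2\lesssim|\operatorname{tr}PG|\lesssim\Lambda.\tag{30}$$

Now $-\pi^{-1}\arg\det(S-\lambda)$ is the number of eigenvalues of $S$ below $\lambda$. By (9), $X^TX/(1-p)-S$ has rank at most $t_0+J=O(\Lambda)$. The matrices $X^TX$ and $XX^T$ have the same positive eigenvalues. So interlacing, (29) and (30) give
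$$\big|\#\{i:\lambda_i>\lambda\}-m\nu(\lambda,\infty)\big|\le C_AK^C\log n.\tag{31}$$

**Uniformity in $\lambda$.** Choose at most $3n$ points of $\mathcal B_{\vartheta/2}$, avoiding the finitely many excluded values. Choose them so that their convex hull contains $\mathcal B_\vartheta$, and consecutive points enclose $\nu$-mass at most $1/m$. Then (31) holds at all of them outside probability $n^{-A-1}+3n^{-A-2}\le n^{-A}$. Monotonicity of the counting function completes the proof. ∎

### Proof of Corollary 2

We have $\lambda(\theta)\ge(k-1)\sin^2\theta$ and $dk-\lambda(\theta)\ge(\sqrt{(d-1)(k-1)}-1)^2\ge c\,dk$. So the density of $\nu$ in the variable $\theta$ is bounded by an absolute constant, and $\nu(\mathcal B_\vartheta^c)\le C\vartheta$.

For (a), take $\vartheta$ to be a small multiple of $\epsilon$. On $\mathcal B_\vartheta$ the density of $\nu$ is bounded below by a constant times $1/k$. Inverting the estimate of Theorem 1 gives (a).

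For (b), Theorem 1 and monotonicity bound the distance by $O(\vartheta+\vartheta^{-C}(\log n)/n)$. Take $\vartheta=n^{-1/(C+2)}$.

For (c), the image of $\nu$ under $\lambda\mapsto\lambda/k$ has density
$$\frac{\alpha\sqrt{(\lambda_+/k-x)(x-\lambda_-/k)}}{2\pi x(1-x/d)},\qquad\lambda_\pm/k=x_\pm+O(1/d).$$
On $[x_-+\epsilon,x_+-\epsilon]$ this differs from the Marčenko–Pastur density by $O(1/d)$. Apply Theorem 1 at both endpoints of $kI$. ∎

### Proof of Corollary 3

Take $d=2$, $m=N$ and $n=Nk/2$. Then $X$ is the incidence matrix of a loopless $k$-regular multigraph, and $XX^T-kI$ is its adjacency matrix.

A multigraph with edge multiplicities $\ell_e$ arises from $n!/\prod_e\ell_e!$ matrices. Its law is therefore that of the configuration model conditioned to have no loops. For fixed $k$, the configuration model is simple with probability bounded below, and is then uniform [B].

The translate of $\nu$ by $-k$ is the Kesten–McKay law, with density
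$$\frac{k\sqrt{4(k-1)-x^2}}{2\pi(k^2-x^2)}.$$
The factor $1-p=1-2/N$ moves eigenvalues by $O(1/N)$. Conditioning Corollary 2(a) on simplicity proves the claim. ∎
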